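\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\res}{res}

\newtheorem{theorem}{Theorem}[section]
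\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Shifted convolutions in short intervals]{Square-root cancellation for shifted convolutions in short intervals over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the additive divisor problem of arbitrary order in $\Fq[T]$, with $q$ fixed and large. For all $2\leqs k\leqs l$ we obtain an asymptotic formula for the sum of $d_k(f)d_l(f+h)$ over every interval $I$ of polynomials of degree $n$ with $|I|\geqs q^{\epsilon n}$. In large characteristic, for fixed $h$ and $|I|\leqs q^{n/k}$, the error term is $O(|I|^{1/2+\epsilon})$. More generally, any correlation of divisor, M\"obius and von Mangoldt functions at the points $f+c_1h,\dots,f+c_rh$, with $c_i\in\Fq$, is equidistributed among intervals of every length $|I|\geqs q^{\epsilon n}$ with this error term. Consequently its Dirichlet series, twisted by any nontrivial short interval character, is holomorphic for $\Re(s)>1/2+\epsilon$. The proof uses changes of coordinate to control the cohomology at infinity.
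\end{abstract}
\maketitle

\section{Introduction}

The additive divisor problem asks for the behaviour of
\begin{equation}\label{inZ}
\sum_{X<n\leqs X+Y}d_k(n)d_l(n+h),
\end{equation}
where $d_k$ counts ordered factorizations into $k$ factors and $h\neq0$. Suppose first that $Y=X$. For $k=l=2$ the asymptotic is due to Ingham \cite{ingham} and the lower order terms to Estermann \cite{estermann}. Deshouillers and Iwaniec \cite{DI} obtained the error term $O(X^{2/3+\epsilon})$. Power savings are also known if just one of $k,l$ equals $2$, see \cite{drappeau,topa}. For $k,l\geqs3$ the leading term was found only recently, by Walsh \cite{walsh}. The application to moments of the zeta function calls for far more, and Conrey and Gonek \cite{CG} conjectured an error term of square-root size for $k=l$.

For a short interval, square-root cancellation would mean an error term $O(Y^{1/2}X^\epsilon)$ in \eqref{inZ}. This cannot be reached by subtracting two long sums, since already for $k=l=2$ the error in the long sum is $\Omega(X^{1/2})$, by Motohashi \cite{motohashi}.

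We study the corresponding sums in $\Fq[T]$, where $q$ is a power of a prime $p$. Let $\cM_n$ be the set of monic polynomials of degree $n$. An \emph{interval} in $\cM_n$ is a set
\[
I=\{f\in\cM_n:\deg(f-f_0)<H\},\qquad f_0\in\cM_n,\quad 0\leqs H\leqs n,
\]
so that $|I|=q^H$. The analogue of \eqref{inZ} is
\begin{equation}\label{inFF}
\sum_{f\in I}d_k(f)d_l(f+h).
\end{equation}

For results with $n$ fixed and $q\to\infty$ we refer to \cite{ABSR,GS,KR}. Our concern is with $q$ fixed and $n\to\infty$. When $k=l=2$ and $I=\cM_n$ there is an exact formula for $\deg(h)<n$, and Florea, Lal\'in, Malik and Sahay \cite{FLMS} proved an asymptotic for $\deg(h)<(2-\epsilon)n$ by Voronoi summation. For large $q$, Sawin obtained nearly square-root cancellation for a \emph{single} divisor function in short intervals \cite{sawinshort} (when $p$ is large) and in progressions to squarefree moduli \cite{sawinprog}. For correlations of $\mu$ and $\Lambda$ over all of $\cM_n$, power savings were proved by Sawin and Shusterman \cite{SS} and by Gou, Wang and Xu \cite{GWX}.

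We show that nearly square-root cancellation holds in \eqref{inFF} for all $k$ and $l$. Throughout we put $|h|=q^{\deg(h)}$ and
\[
\vartheta=\frac12+\frac1{p+1}.
\]
We write $Q_{k,l}(n;h)$ for the expected main term, a polynomial in $n$ of degree $k+l-2$ defined in \eqref{defQ}. Implied constants may depend on $q$ and on the arithmetic functions involved, but the constants called $C$ do not depend on $q$.

\begin{theorem}\label{main}
Let $2\leqs k\leqs l$. There is $C=C(k,l)$ such that, for every $h\neq0$ with $\deg(h)<n$ and every interval $I\subset\cM_n$,
\[
\sum_{f\in I}d_k(f)d_l(f+h)=|I|\,Q_{k,l}(n;h)+E,
\]
where
\[
E\ll C^n\Big(\min\big\{|h|^{1/2}|I|^{\vartheta},\,|I|^{5/6}\big\}+|I|\,q^{-(1-\vartheta)n/k}\Big).
\]
\end{theorem}

If $q\geqs q_0(k,l,\epsilon)$, this is an asymptotic formula with a power saving for all $|I|\geqs q^{\epsilon n}$, in every characteristic and uniformly in the shift. In large characteristic it gives the following.

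\begin{corollary}\label{sqrt}
Let $2\leqs k\leqs l$ and $\epsilon>0$, and suppose that $p\geqs p_0(k,l,\epsilon)$. Then for fixed $h\neq0$ and every interval $I\subset\cM_n$ with $q^{\epsilon n}\leqs|I|\leqs q^{n/k}$ we have, as $n\to\infty$,
\[
\sum_{f\in I}d_k(f)d_l(f+h)=|I|\,Q_{k,l}(n;h)+O_h\big(|I|^{1/2+\epsilon}\big).
\]
\end{corollary}

The restriction $|I|\leqs q^{n/k}$ comes only from evaluating the mean over $\cM_n$. The comparison of a short interval with that mean needs no such restriction, and it applies to any number of shifts. This is the principal new result of the paper.

\begin{theorem}\label{equi}
Let each of $\phi_1,\dots,\phi_r$ be a divisor function $d_k$ or, if $p$ is odd, one of $\mu$ and $\Lambda$. There is $C=C(\phi_1,\dots,\phi_r)$ with the following property. Let $c_1,\dots,c_r\in\Fq$, let $h\neq0$ have degree less than $n$, and put
\[
\Phi(f)=\phi_1(f+c_1h)\cdots\phi_r(f+c_rh).
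\]
Then for every interval $I\subset\cM_n$,
\[
\sum_{f\in I}\Phi(f)-\frac{|I|}{q^n}\sum_{f\in\cM_n}\Phi(f)\ll C^n\min\Big\{|h|^{1/2}|I|^{\vartheta},\ |I|^{\max\{\vartheta,\,1-1/(2r)\}}\Big\}.
\]
\end{theorem}

Examples are $d(f-h)d(f)d(f+h)$ and $\Lambda(f)\Lambda(f+h)\cdots\Lambda(f+(r-1)h)$. For $r=1$ and $\phi_1=d_k$, such an estimate is the theorem of \cite{sawinshort}, which has the slightly better exponent $\frac12+\frac1{2p}$. The variance computed in \cite{KRRR} shows that, even in that case, the exponent cannot be lowered below $1/2$.

Theorem~\ref{equi} also bounds long sums twisted by the analogues of $n^{it}$, which are defined in \S\ref{subsec:basics}.

\begin{theorem}\label{twist}
In the setting of Theorem~\ref{equi}, let $\chi$ be a nontrivial short interval character of length $L\leqs n$. Then
\[
\sum_{f\in\cM_n}\chi(f)\Phi(f)\ll C^n|h|^{1/2}q^{\vartheta n+(1-\vartheta)L}.
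\]
Hence $\sum_{\deg(f)>\deg(h)}\chi(f)\Phi(f)|f|^{-s}$, summed over monic $f$ by degree, converges and is holomorphic for $\Re(s)>\vartheta+\log_qC$.
\end{theorem}

Finally, by \cite[Theorem 1.6]{GWX}, for odd $q>10^{200}$ and nonzero $h$ of degree less than $n$ one has
\begin{equation}\label{gwx}
\sum_{f\in\cM_n}\Lambda(f)\Lambda(f+h)=q^n\mathfrak S(h)+O(q^{23n/24}),
\end{equation}
where $\mathfrak S(h)=\prod_{P\mid h}(1-|P|^{-1})^{-1}\prod_{P\nmid h}(1-(|P|-1)^{-2})$. We deduce a count of prime pairs in short intervals.

\begin{corollary}\label{primes}
Let $q>10^{200}$ be odd and let $h\neq0$ have degree less than $n$. For every interval $I\subset\cM_n$ with $|I|\leqs q^{n/12}$,
\[
\sum_{f\in I}\Lambda(f)\Lambda(f+h)=|I|\,\mathfrak S(h)+O\big(C^n|h|^{1/2}|I|^\vartheta\big),
\]
with $C$ absolute.
\end{corollary}

\begin{remark}
We do not prove square-root cancellation for the untwisted sum over all of $\cM_n$. Theorem~\ref{equi} shows that any larger secondary term must be spread evenly over all intervals, like the contribution of an exceptional eigenvalue over $\mathbb Z$. We also do not evaluate the mean over $\cM_n$ for $r\geqs3$, and our bounds are trivial for small $q$.
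\end{remark}

Here is an outline of the proof of Theorem~\ref{equi}. Passing from $\cM_n$ to $I$ one coefficient at a time, we are led to sums of $\Phi(f)$ over an interval of size $q^H$, twisted by an additive character of the coefficient of $T^{H-1}$. As in \cite{sawinshort,sawinprog}, we show that there is no cohomology far above the middle degree, and then apply Deligne's theorem and Katz's bound for Betti numbers. The difficulty lies at infinity. There the polynomials $f+c_ih$ all degenerate to a single polynomial $g$, and the variety of their factorizations becomes very singular.

We compactify the interval by rescaling $T$, so that the boundary consists of polynomials $g=T^n+b_{H-1}T^{H-1}+\dots+b_0$. A substitution in $T$ that carries $f/h$ to $\tilde f/h$ identifies the zeros of $f+ch$ with those of $\tilde f+ch$ for all constants $c$ at once. If such substitutions can move $b_{H-1}$, then the additive character kills the cohomology at $g$, however singular the point may be. For constant $h$ in characteristic zero, the substitutions exist as soon as $\gcd(g,g')$ has degree less than $H$. This holds for every $g\neq T^n$, because $\gcd(g,g')$ divides $ng-Tg'$. In general the corresponding condition fails only on a set of dimension about $2H/(p+1)+\deg(h)$ at most.

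Trivializing a deformation by a change of coordinate is a standard device of singularity theory. The use of local product structures at the boundary goes back, in this subject, to Sawin \cite{sawinprog}. The mean over $\cM_n$ in Theorem~\ref{main} is evaluated by opening $d_k$ and using the distribution of $d_l$ in progressions. That step is essentially an application of \cite{sawinprog}; we include a proof because we need moduli that are not squarefree.

\section{Preliminaries and Notation}

The constant $C$ may change from line to line. We write $[u^n]F$ for the coefficient of $u^n$ in $F$.

\subsection{Basics of function fields}\label{subsec:basics}
The letter $P$ denotes a monic irreducible polynomial, $v_P$ its valuation, and $\mathcal O_P$ the completion of $\Fq[T]$ at $P$, with its Haar probability measure. We write $\rad(a)$ for the product of the distinct monic irreducible factors of $a$. Fix a nontrivial additive character $\psi$ of $\Fq$.

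A \emph{short interval character of length $L$} is a character of the group
\[
\big(1+T^{-1}\Fq[[T^{-1}]]\big)\big/\big(1+T^{-L-1}\Fq[[T^{-1}]]\big),
\]
evaluated at $f/T^{\deg(f)}$. For $n\geqs L$, the map from $\cM_n$ onto this group has as fibres the $q^L$ intervals of size $q^{n-L}$.

\subsection{The expected main term}
For $\xi\in\mathcal O_P\setminus\{0\}$ and $\bu=(u_1,\dots,u_k)$ with $|u_i|<q$, put
\[
X_P(\xi;\bu)=\Big(1-\frac1{|P|}\Big)^{-1}\prod_{i=1}^k\Big(1-\frac{u_i^{\deg(P)}}{|P|}\Big)\sum_{j_1+\dots+j_k=v_P(\xi)}\ \prod_{i=1}^ku_i^{j_i\deg(P)}.
\]
Let $Y_P(\xi;v)$ be the same expression in $l$ variables, all equal to $v$. Both functions have integral $1$ over $\mathcal O_P$. Define
\[
A(\bu;v)=\prod_P\int_{\mathcal O_P}X_P(\xi;\bu)Y_P(\xi+h;v)\,d\xi
\]
and
\begin{equation}\label{defQ}
Q_{k,l}(n;h)=\res_{u=1}\res_{v=1}\frac{A(u,\dots,u;v)}{(1-u)^k(1-v)^l(uv)^{n+1}}.
\end{equation}
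The leading coefficient of $Q_{k,l}$ is $A(1,\dots,1;1)/((k-1)!\,(l-1)!)$, the analogue of the constant in \cite{walsh}. One has $Q_{2,2}(n;1)=(n+1)^2-(n-1)^2/q$, in agreement with \cite{FLMS}.

\begin{lemma}\label{euler}
Let $\alpha,\beta\geqs0$ with $\alpha+\beta\leqs3/4$. The product $A(\bu;v)$ converges absolutely and uniformly for $|u_i|\leqs q^\alpha$, $|v|\leqs q^\beta$, and is $\ll C^{\deg(h)}$ there.
\end{lemma}

\begin{proof}
The factor at $P$ equals $1+\int(X_P(\xi)-1)(Y_P(\xi+h)-1)\,d\xi$. If $v_P(\xi)=0$ then $X_P-1\ll|P|^{\alpha-1}$. If $v_P(\xi)=j\geqs1$ then $X_P\ll(j+1)^k|P|^{j\alpha}$, so the integral of $|X_P-1|$ over $P\mathcal O_P$ is also $\ll|P|^{\alpha-1}$. The same holds for $Y_P$, with $l$ and $\beta$. For $P\nmid h$, at most one of $\xi$ and $\xi+h$ is divisible by $P$, so the factor is $1+O(|P|^{\alpha+\beta-2})$. For $P\mid h$, sorting by $j=\max\{v_P(\xi),v_P(\xi+h)\}$ shows that it is $\ll\sum_j(j+1)^{k+l}|P|^{-j/4}\ll1$. None of these constants depends on $q$.
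\end{proof}

\subsection{Sheaves attached to arithmetic functions}
Fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\mathbb C$. Sheaves are constructible $\Ql$-sheaves, cohomology is taken over $\Fb$, and $\cL_\psi(F)$ is the Artin--Schreier sheaf of a function $F$.

Let $g$ be a monic polynomial of degree $n$ whose coefficients are regular functions on a variety $S$. The reduced scheme
\[
Z(g)=\Big\{(s,x_1,\dots,x_n):g_s=\prod_i(T-x_i)\Big\}
\]
is finite over $S$. We write $\cK(g)$ for the direct image of $\Ql$ from $Z(g)$. Its formation commutes with base change, it carries an action of $S_n$, and it is pointwise pure of weight $0$. When $g$ is the universal monic polynomial over $\BA^n$ we write simply $\cK$.

\begin{lemma}\label{intrinsic}
Let $S$ be affine, let $g,\tilde g\in\mathcal O(S)[T]$ be monic of degree $n$, and suppose that $T\mapsto\theta(T)$ defines an isomorphism $\mathcal O(S)[T]/(g)\to\mathcal O(S)[T]/(\tilde g)$. Then $\cK(g)\cong\cK(\tilde g)$.
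\end{lemma}

\begin{proof}
On each geometric fibre, $\theta$ maps the roots of $\tilde g$ bijectively to those of $g$ and preserves multiplicities. So $(x_i)\mapsto(\theta(x_i))$ is a morphism $Z(\tilde g)\to Z(g)$ over $S$. The inverse isomorphism of algebras gives its inverse.
\end{proof}

\begin{lemma}\label{betti}
Let $\phi_1,\dots,\phi_r$ be as in Theorem~\ref{equi}. On $\cM_n$, each $\phi_i$ is a sum of at most $C^n$ terms, each of which is plus or minus the trace function of a direct summand of $\cK$. Choose one such summand $\cF_i$ for each $i$. If $V\subset\BA^n$ is an affine subspace, $\tau_1,\dots,\tau_r$ are translations of $\BA^n$, and $F$ is a linear form (possibly zero), then
\[
\sum_j\dim H^j_c\Big(V,\cL_\psi(F)\otimes\bigotimes_i\tau_i^*\cF_i\Big)\leqs C^n.
\]
\end{lemma}

\begin{proof}
We use the following consequence of \cite[Theorem 12]{katz}. If $W\subset\BA^{N_1}$ is defined by $N_2$ equations of degree at most $D$ and $F$ is linear, then $\sum_j\dim H^j_c(W,\cL_\psi(F))\leqs C_D^{N_1+N_2}$, with $C_D$ depending only on $D$. By base change and the K\"unneth formula, it therefore suffices to write each summand, over $\Fb$ and up to a shift, as $R\pi_!\cL_\psi(F_0)$. Here $\pi:W\to\BA^n$ should be a coordinate projection, $F_0$ should be linear, and $W$ should be defined by $O(n)$ equations of bounded degree in $O(n)$ variables.

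For $d_k$, take the invariants of $S_{n_1}\times\dots\times S_{n_k}$ in $\cK$, for each $(n_1,\dots,n_k)$ with sum $n$. This is the direct image of $\Ql$ from the variety $f=a_1\cdots a_k$, with $a_i$ monic of degree $n_i$.

For $\mu$ and $\Lambda$, put $\mu_e(f)=\sum_{f=ab,\,b\in\cM_e}\mu(b)$. On $\cM_n$ we have $\mu=\mu_n$ and $\Lambda=\sum_e(n-e)\mu_e$. The function $(-1)^e\mu_e$ is the trace function of the part of $\cK$ on which $S_{n-e}\times S_e$ acts by the sign of the second factor. For odd $p$, this sheaf is the direct image with compact supports, from the variety of factorizations $f=ab$ with $b$ squarefree, of the quadratic Kummer sheaf of $\operatorname{disc}(b)$. The case $e=0$ is trivial. For $e\geqs1$ define $W$ by the polynomial identities
\[
f=ab,\qquad y_1b+y_2b'=1,\qquad x^2b'=y_3b+z,
\]
where $x,y_1,y_2,z$ have degree less than $e$ and $y_3$ has degree less than $2e$. (A low degree model of the squarefree locus is used for the same purpose in \cite{GWX}.) The identities force $b$ to be squarefree, and they determine $y_1,y_2,y_3,z$ from $b$ and $x$. Let $F_0=[T^{e-1}]z$. By the residue theorem $F_0=\sum_{b(\beta)=0}x(\beta)^2$, a quadratic form in $x$ of determinant $\operatorname{disc}(b)$. The evaluation of quadratic Gauss sums shows that the direct image of $\cL_\psi(F_0)$ along the $x$-variables is the required Kummer sheaf, placed in degree $e$.
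\end{proof}

\subsection{Three cohomological lemmas}

\begin{lemma}\label{support}
Let $\mathcal C$ be a bounded constructible complex on a proper variety $Y$, with $\dim\supp\mathcal H^j(\mathcal C)\leqs\min\{\beta,N-j\}$ for all $j$. Then $H^i(Y,\mathcal C)=0$ for $i>N+\beta$.
\end{lemma}

\begin{proof}
If $H^{i-j}(Y,\mathcal H^j(\mathcal C))\neq0$ then $i-j\leqs2\min\{\beta,N-j\}\leqs\beta+N-j$.
\end{proof}

The next lemma is a variant of the vanishing at infinity of the Fourier kernel \cite{KL}.

\begin{lemma}\label{clean}
Let $\cF$ be a sheaf on a variety $S$ over $\Fb$, let $t,b$ be regular functions on $S$, and let $w\geqs1$. Write $j$ for the inclusion of $\{t\neq0\}$. Suppose that $\sigma_1,\sigma_2:R\to S$ satisfy $t\circ\sigma_1=t\circ\sigma_2$ and $\sigma_1^*\cF\cong\sigma_2^*\cF$, and that the maps
\[
\sigma_2:R\to S,\qquad(\sigma_1,b\circ\sigma_2):R\to S\times\BA^1
\]
are smooth. Then $Rj_*(\cF\otimes\cL_\psi(b/t^w))$ vanishes on $\sigma_2(R)\cap\{t=0\}$.
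\end{lemma}

\begin{proof}
Let $z$ be the coordinate on $\BA^1$ and put $\cG=Rj_*(\cF\otimes\cL_\psi(z/t^w))$ on $S\times\BA^1$. By smooth base change, $\cG$ and the complex in the statement have isomorphic pullbacks to $R$. So it suffices to show that $\cG$ vanishes where $t=0$.

The map $\alpha(s,z,y)=(s,z+t^wy)$ from $S\times\BA^2$ to $S\times\BA^1$ is smooth. Smooth base change and the projection formula give $\alpha^*\cG\cong\cG\boxtimes\cL_\psi(y)$. Restrict this to a line $\{(s,z)\}\times\BA^1$ with $t(s)=0$. The map $\alpha$ contracts the line, so the left side has constant cohomology sheaves. Those of the right side are sums of copies of $\cL_\psi(y)$. Hence the stalk of $\cG$ at $(s,z)$ is zero.
\end{proof}

\begin{lemma}\label{meansq}
Let $\cA,\cB$ be mixed lisse sheaves on a smooth geometrically connected variety $U$ over $\Fq$. Let $\tau_\nu$ be the difference of their trace functions on $U(\mathbb F_{q^\nu})$. If the mean of $|\tau_\nu|^2$ is $O(q^{\nu w})$ as $\nu\to\infty$, with any implied constant, then $|\tau_1|\leqs(\rk\cA+\rk\cB)q^{w/2}$ everywhere.
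\end{lemma}

\begin{proof}
We may assume that $\cA$ and $\cB$ are semisimple with no common constituent. Each constituent is pure \cite[\S3.4]{weil2}, and it suffices to show that the largest weight $w'$ that occurs is at most $w$. Let $\cA',\cB'$ be the parts of weight $w'$. Apply the trace formula and Deligne's bound \cite[Th\'eor\`eme 3.3.1]{weil2} to the virtual sheaf $(\cA'-\cB')\otimes(\cA'-\cB')^\vee$. This shows that the mean of $q^{-\nu w'}|\tau_\nu|^2$ is $\sum_\zeta m_\zeta\zeta^\nu+o(1)$, where $\zeta$ runs over the eigenvalues of Frobenius on the geometric coinvariants, all of modulus $1$, and $m_\zeta$ is the virtual multiplicity. Tensor products of semisimple representations are semisimple in characteristic zero, so $m_1=\dim\End(\cA')+\dim\End(\cB')>0$. Averaging over $\nu$, we see that this mean does not tend to zero. Thus $w'\leqs w$.
\end{proof}

\section{Changes of coordinate}\label{sec:coord}

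In this section and the next we work over $\Fb$.

\subsection{Short intervals}\label{subsec:int}
Let $h,c_1,\dots,c_r$ be as in Theorem~\ref{equi} and put $m=\deg(h)$. Let $1\leqs H\leqs n$, and let $\bI\cong\BA^H$ be the variety of polynomials $f$ with $\deg(f-f_0)<H$. We may assume that $f_0$ has no terms of degree less than $H$. For $\lambda\in\Fq^\times$, consider on $\bI$ the sheaf
\[
\cG=\cL_\psi\big(\lambda[T^{H-1}]f\big)\otimes\bigotimes_{i=1}^r\cK(f+c_ih).
\]

Let $S=\BA^{H+1}$ have coordinates $t,b_0,\dots,b_{H-1}$, and define polynomials over $S$ by
\[
g=t^nf_0(T/t)+\sum_{i<H}b_iT^i,\qquad\eta=t^mh(T/t),\qquad g_i=g+c_it^{n-m}\eta.
\]
Each $g_i$ is monic of degree $n$. We write points of $S$ as $(t,g)$. At $t=0$, every $g_i$ equals $g=T^n+\sum b_iT^i$, and $\eta$ is a nonzero constant times $T^m$.

Let $\Gm$ act on $S$ with weight $1$ on $t$ and weight $n-i$ on $b_i$. The quotient of $S\setminus\{0\}$ is a weighted projective space $\overline\bI$. Its open subset $\{t\neq0\}$ is identified with $\bI$ by $f=t^{-n}g(tT)$, and then $f+c_ih=t^{-n}g_i(tT)$. By Lemma~\ref{intrinsic}, the pullback of $\cG$ to $\{t\neq0\}\subset S$ is
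\[
\cG_S=\cL_\psi\big(\lambda b_{H-1}/t^{n-H+1}\big)\otimes\cF,\qquad\cF=\bigotimes_{i=1}^r\cK(g_i).
\]
Finally, let
\begin{equation}\label{defB}
B=\Big\{(0,g)\in S:\deg\gcd\big(g^r,\ g'T^m-g\,(T^m)'\big)\geqs H\Big\}.
\end{equation}
This set is closed and stable under $\Gm$.

\begin{proposition}\label{boundary}
Let $j:\bI\to\overline\bI$ be the inclusion. Then $Rj_*\cG$ vanishes at every point of $\overline\bI\setminus\bI$ outside the image of $B\setminus\{0\}$.
\end{proposition}

\begin{proof}
We first show that $Rj_*\cG_S$ vanishes at each $(0,g_*)\notin B$. Consider the affine space of tuples $(t,g,\tilde g,y)$, where $(t,g)$ and $(t,\tilde g)$ lie in $S$ and $y$ is a polynomial of degree less than $rn$. Put
\[
\theta=T+\eta y,\qquad\omega=\eta(\theta)/\eta,\qquad F=g(\theta)-\omega\tilde g.
\]
By Taylor expansion, $\omega$ is a polynomial in $T$ and in the coordinates, of the form $1+\eta'y$ plus a multiple of $y^2$. Let $R$ be the subscheme defined by the $rn$ equations
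\begin{equation}\label{defR}
F\equiv0\pmod{\tilde g_1\cdots\tilde g_r}.
\end{equation}
Let $\sigma_1,\sigma_2:R\to S$ be the projections to $(t,g)$ and $(t,\tilde g)$. The point $z_*=(0,g_*,g_*,0)$ lies on $R$.

On $R$ we have, for each $i$,
\[
g_i(\theta)=g(\theta)+c_it^{n-m}\omega\eta=F+\omega\tilde g_i\equiv0\pmod{\tilde g_i}.
\]
So $T\mapsto\theta$ defines a homomorphism $\mathcal O(R)[T]/(g_i)\to\mathcal O(R)[T]/(\tilde g_i)$. Both sides are free of rank $n$, and the map is the identity at $z_*$. After shrinking $R$ around $z_*$ it is an isomorphism, and Lemma~\ref{intrinsic} gives $\sigma_1^*\cF\cong\sigma_2^*\cF$.

The polynomial $F$ is identically zero at $z_*$, so the variation of the modulus in \eqref{defR} does not contribute to the differential of these equations at $z_*$. On tangent vectors with $\dot t=0$, that differential is
\[
(\dot g,\dot{\tilde g},\dot y)\longmapsto\dot g-\dot{\tilde g}+(g_*'\eta_*-g_*\eta_*')\,\dot y\ \in\ \Fb[T]/(g_*^r),
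\]
where $\eta_*$ is the value of $\eta$ at $t=0$. The terms in $\dot y$ fill out the ideal generated by $D=\gcd(g_*^r,g_*'\eta_*-g_*\eta_*')$. By assumption $\deg(D)\leqs H-1$, so the polynomials of degree at most $H-2$ represent all classes modulo $D$.

Thus the differential is surjective in the variables $y,\tilde b_0,\dots,\tilde b_{H-2}$ alone. By the Jacobian criterion, the projection to the remaining variables, which is $(\sigma_1,b_{H-1}\circ\sigma_2)$, is smooth at $z_*$. The differential is also surjective in the variables $y,b_0,\dots,b_{H-1}$, so $\sigma_2$ is smooth at $z_*$. After shrinking $R$ again, Lemma~\ref{clean} shows that $Rj_*\cG_S$ vanishes at $(0,g_*)$.

It remains to descend to $\overline\bI$. The boundary is covered by the charts $\{b_i\neq0\}$. Fix $i$, let $V=\{b_i=1\}\subset S$, and let $\varpi$ be the map from $V$ onto this chart. The action map $V\times\Gm\to\{b_i\neq0\}\subset S$ is a base change of the $(n-i)$-th power map of $\Gm$. It is therefore the composite of a universal homeomorphism and an \'etale map, and pullback along it commutes with $Rj_*$. So does pullback along $V\times\Gm\to V$. Hence $Rj_*\varpi^*\cG$ vanishes at the points of $V\setminus B$ with $t=0$.

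Up to a universal homeomorphism, $\varpi$ is the quotient by a finite group. So on this chart $\cG$ is a direct summand of $\varpi_*\varpi^*\cG$, and $Rj_*\cG$ is a direct summand of $\varpi_*Rj_*\varpi^*\cG$. The proposition follows.
\end{proof}

\subsection{Arithmetic progressions}\label{subsec:prog}
Let $a,c\in\Fq[T]$ with $a$ monic and $N=n-\deg(a)\geqs2$. Let $G$ be the algebraic group of units modulo $a$, an open subset of $\BA^{\deg(a)}$. Regard polynomials $g$ of degree at most $n$ as sections of $\mathcal O(n)$ on $\BP^1$, write $t=[T^n]g$, and put
\[
X=\{(\gamma,[g])\in G\times\BP^n:g\equiv t\gamma c\pmod a\}.
\]
The projection $\pi:X\to G$ is a $\BP^N$-bundle. The part of the fibre over $\gamma$ where $t\neq0$ consists of the monic $f$ of degree $n$ with $f\equiv\gamma c\pmod a$. Let $\cF$ now denote the sheaf $\cK(f)$ on $\{t\neq0\}$, extended by zero to $X$.

We cover $X$ by finitely many charts as follows. Choose a finite point of $\BP^1$ that is not a zero of $a$, restrict to those $g$ that do not vanish there, and change the coordinate $T$ so that this point becomes $\infty$. We can then normalize $g$ to be monic of degree $n$. The zeros of $a$ and the old point at infinity together form the divisor of a monic polynomial $a_*$ of degree $\deg(a)+1$. Extending $\gamma$ by the value $1$ at the old point at infinity, we view it as a unit modulo $a_*$. The conditions on $g$ and $t$ then read $g\equiv t\gamma c_*\pmod{a_*}$, for a fixed $c_*$. Writing $\langle\cdot\rangle$ for the remainder modulo $a_*$, the chart has coordinates $(\gamma,t,b)$, where
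\[
g=\langle t\gamma c_*\rangle+a_*b,\qquad b\text{ monic of degree }N-1.
\]
On this chart $\cF$ is $\cK(g)$, extended by zero across $t=0$.

\begin{proposition}\label{ula}
In each chart, $\cF$ is universally locally acyclic over $G$ near every point where $\deg\gcd(g,g')\leqs N-1$.
\end{proposition}

\begin{proof}
Consider pairs of points $(\gamma,t,b)$, $(\tilde\gamma,t,\tilde b)$ of the chart, together with a polynomial $y$ of degree less than $n$. Put $\theta=T+a_*y$ and $\omega=\langle\gamma/\tilde\gamma\rangle$. Then $g(\theta)-\omega\tilde g$ is divisible by $a_*$; call the quotient $F$. Let $R$ be defined by $F\equiv0\pmod{\tilde g}$, with projections $\sigma_1,\sigma_2$ to the chart. Let $z_*\in R$ have $y=0$ and both projections equal to the given point, whose polynomial we call $g_*$.

On $R$ we have $g(\theta)\equiv0\pmod{\tilde g}$, so $\sigma_1^*\cF\cong\sigma_2^*\cF$ near $z_*$, as before. Again $F$ is identically zero at $z_*$. The differential of the equations in the variables $b,\tilde b,y$ is
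\[
\dot b-\dot{\tilde b}+g_*'\dot y\ \in\ \Fb[T]/(g_*).
\]
By hypothesis it is surjective in $(\tilde b,y)$, and also in $(b,y)$. Hence $(\sigma_1,\tilde\gamma):R\to X\times G$ and $\sigma_2:R\to X$ are smooth at $z_*$.

The pullback of $\cF$ to $X\times G$ is universally locally acyclic over the second factor \cite[Corollaire 2.16]{finitude}. This property is local on the source for the smooth topology. So it holds near $z_*$ for $\sigma_2^*\cF\cong\sigma_1^*\cF$ relative to $\tilde\gamma=\pi\circ\sigma_2$, and then near the given point for $\cF$ relative to $\pi$.
\end{proof}

\section{Vanishing of cohomology}

We first bound the dimension of the sets on which the constructions of \S\ref{sec:coord} fail.

\begin{lemma}\label{dimension}
Let $a,\eta\in\Fb[T]$ be nonzero and coprime, and let $r,H\geqs1$. Let $V=\{g_*+ab:\deg(b)<H\}$ be an affine space of nonzero polynomials. Put $W(g)=g'\eta-g\eta'$ and
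\[
B=\{g\in V:\deg\gcd(g^r,W(g))\geqs H\}.
\]
Then
\[
\dim B\leqs\frac{2H}{p+1}+\deg(\eta)+\deg\Big(\frac a{\rad(a)}\Big)+1.
\]
If $a=1$, then also $\dim B\leqs\max\{\frac2{p+1},1-\frac1r\}H+1$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of zeros of $a\eta$. For $x\in\Fb$ put $\alpha_x=\ord_x(a)$ and $m_x=\ord_x(\eta)$. Comparing leading terms, we see that for any polynomial $F$,
\begin{equation}\label{order}
\ord_x(F)=\nu\not\equiv m_x\pmod p\quad\Longrightarrow\quad\ord_xW(F)=\nu+m_x-1.
\end{equation}
For $g\in V$ put $j_x=\ord_x(g)$ and $o_x=\min\{rj_x,\ord_xW(g)\}$. Call a root $x$ of $g$ with $\eta(x)\neq0$ \emph{tame} if $p\nmid j_x$ and \emph{wild} otherwise. A tame root has $o_x=j_x-1$, and a wild root has $o_x\geqs j_x\geqs p$.

If $g\in B$ then $\sum_xo_x\geqs H$. We may therefore choose integers $0\leqs e_x\leqs o_x$ with $\sum_xe_x=H$, such that $e_x\in\{0,o_x\}$ with at most one exception. Call $x$ \emph{marked} if $e_x>0$; every marked point is a root of $g$. Then $B$ is covered by the images of finitely many varieties. Each of them parametrizes $g$ together with its marked points outside $\Sigma$, while the marked points in $\Sigma$ and the numbers $j_x,o_x,e_x$ at all marked points are prescribed.

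Take one such variety, and fix the positions of the wild marked points outside $\Sigma$. This lowers the dimension by at most their number. We bound the dimension of the resulting fibre by that of its tangent spaces. Write $\dot g=a\dot b$ for the $g$-component of a tangent vector.

At a marked point $x$ that still moves, we have $g=(T-x)^{j_x}F$ with $p\nmid j_x$ and $F(x)\neq0$. Thus
\[
\dot g\equiv-j_x\dot x(T-x)^{j_x-1}F\pmod{(T-x)^{j_x}}.
\]
So $\dot x$ is determined by $\dot g$, and $\ord_x(\dot b)\geqs j_x-1\geqs e_x$. Since $\deg(\dot b)<H=\sum e_x$, it follows that $\dot b$ embeds the tangent space in $\bigoplus\Fb[T]/(T-x)^{e_x}$, the sum being over the fixed marked points. Its image in the summand at $x$ has dimension $n_x$, the number of values in $[\alpha_x,\alpha_x+e_x)$ taken by $\nu=\ord_x(\dot g)$.

At a fixed point, $\ord_x(\dot g)\geqs j_x$ and $\ord_xW(\dot g)\geqs o_x$, because $W$ is linear. By \eqref{order}, either $\nu\equiv m_x\pmod p$ or $\nu\geqs o_x-m_x+1$. The first alternative allows at most $\lceil e_x/p\rceil$ values. The second allows at most $\max\{\alpha_x+m_x-1,0\}$, as $e_x\leqs o_x$. There are four cases.
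\begin{itemize}
\item If $\eta(x)=0$, then $n_x\leqs m_x-1+\lceil e_x/p\rceil\leqs m_x+e_x/p$.
\item If $a(x)=0$ and $x$ is tame, then $\nu\geqs j_x=o_x+1$, so $n_x\leqs\alpha_x-1$.
\item If $a(x)=0$ and $x$ is wild, then $n_x\leqs\alpha_x-1+\lceil e_x/p\rceil$.
\item If $x\notin\Sigma$ is wild, then $\nu\neq0$, so $n_x+1\leqs\lceil e_x/p\rceil$. The extra $1$ pays for fixing $x$.
\end{itemize}
For $e\geqs p$ we have $\lceil e/p\rceil\leqs2e/(p+1)$. This applies to every wild marked point with at most one exception, at which $\lceil e/p\rceil\leqs1+e/p$. Summing over $x$ and using $1/p\leqs2/(p+1)$ gives the first bound.

For the second, use $\nu\geqs j_x\geqs e_x/r$ in the first case, which gives $n_x\leqs(1-1/r)e_x$.
\end{proof}

\begin{proposition}\label{vanish}
In the notation of \S\ref{subsec:int}, $H^i_c(\bI,\cG)=0$ for $i>H+\delta$, where
\[
\delta=1+\min\Big\{\frac{2H}{p+1}+\deg(h),\ \max\Big\{\frac2{p+1},1-\frac1r\Big\}H\Big\}.
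\]
\end{proposition}

\begin{proof}
By Lemma~\ref{dimension} with $a=1$ and $\eta=T^m$, the set \eqref{defB} has dimension at most $\delta$. Let $\mathcal C$ be the restriction of $Rj_*\cG$ to $\overline\bI\setminus\bI$. By Proposition~\ref{boundary}, its support has dimension at most $\delta-1$. Since $\bI$ and $j$ are affine, Artin's theorem \cite[Th\'eor\`eme 4.1.1]{BBD} gives $H^i(\bI,\cG)=0$ for $i>H$, and $\dim\supp R^ij_*\cG\leqs H-i$ for all $i$. By Lemma~\ref{support}, $H^i(\overline\bI\setminus\bI,\mathcal C)=0$ for $i>H+\delta-1$. We conclude with the exact sequence
\[
H^{i-1}(\overline\bI\setminus\bI,\mathcal C)\longrightarrow H^i_c(\bI,\cG)\longrightarrow H^i(\bI,\cG).\qedhere
\]
\end{proof}

\begin{proposition}\label{lisse}
In the notation of \S\ref{subsec:prog}, $R^i\pi_*\cF$ is lisse on $G$ for
\[
i>w:=2\vartheta N+\deg\big(a/\rad(a)\big)+3.
\]
\end{proposition}

\begin{proof}
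In a chart, fix $\gamma$ and $t$ and apply Lemma~\ref{dimension} with $(a_*,1,1,N-1)$ in place of $(a,\eta,r,H)$. Now let $t$ vary and use Proposition~\ref{ula}. We find that $\cF$ is universally locally acyclic outside a closed set whose fibres over $G$ have dimension at most
\[
\beta=\frac{2N}{p+1}+\deg\big(a/\rad(a)\big)+2.
\]
After base change to any strictly henselian trait mapping to $G$, the vanishing cycles of $\cF$ are therefore supported in dimension at most $\beta$. Their $i$-th cohomology sheaf is also supported in dimension at most $N-i$, by \cite[4.4.2]{BBD}. By Lemma~\ref{support} they have no cohomology in degrees above $N+\beta$. So all specialization maps of $R^i\pi_*\cF$ are isomorphisms for $i>N+\beta+1=w$.
\end{proof}

\section{Setting up the proof}

Let $I$ be the interval of size $q^H$ around $f_0$. For $H\leqs K\leqs n$ let $I_K$ be the interval of size $q^K$ around $f_0$, so that $I_H=I$ and $I_n=\cM_n$. Inside $I_K$, the interval $I_{K-1}$ is cut out by $[T^{K-1}](f-f_0)=0$. Detecting this with additive characters gives
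\[
\frac1{|I_{K-1}|}\sum_{f\in I_{K-1}}\Phi(f)-\frac1{|I_K|}\sum_{f\in I_K}\Phi(f)=\frac1{q^K}\sum_{\lambda\in\Fq^\times}\psi\big(-\lambda[T^{K-1}]f_0\big)S_K(\lambda),
\]
where
\[
S_K(\lambda)=\sum_{f\in I_K}\Phi(f)\psi\big(\lambda[T^{K-1}]f\big).
\]
Summing over $K$, we obtain
\begin{equation}\label{E1}
\sum_{f\in I}\Phi(f)=\frac{|I|}{q^n}\sum_{f\in\cM_n}\Phi(f)+E_1,\qquad|E_1|\leqs\sum_{K=H+1}^nq^{H-K}\sum_{\lambda\in\Fq^\times}|S_K(\lambda)|.
\end{equation}

For Theorem~\ref{main} we also need the long sum. Opening $d_k$ gives
\[
\sum_{f\in\cM_n}d_k(f)d_l(f+h)=\sum_{n_1+\dots+n_k=n}D(\bn),\qquad D(\bn)=\sum_{a_i\in\cM_{n_i}}d_l(a_1\cdots a_k+h).
\]
The sum $D(\bn)$ is symmetric in $\bn=(n_1,\dots,n_k)$, so we may order $\bn$ to have $n_k\geqs n/k$. Put $a=a_1\cdots a_{k-1}$. As $\deg(h)<n$, the polynomial $aa_k+h$ runs over the elements of $\cM_n$ congruent to $h$ modulo $a$. Define
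\[
U(a,c)=\sum_{\substack{f\in\cM_n\\f\equiv c\ (\mathrm{mod}\ a)}}d_l(f),
\]
and let $\overline U(a)$ be the mean of $U(a,\gamma h)$ over $\gamma\in(\Fq[T]/a)^\times$. Then $D(\bn)=M(\bn)+E_2(\bn)$, where
\begin{equation}\label{E2}
M(\bn)=\sum_{a_1,\dots,a_{k-1}}\overline U(a),\qquad E_2(\bn)=\sum_{a_1,\dots,a_{k-1}}\big(U(a,h)-\overline U(a)\big).
\end{equation}

\section{Evaluating the main term}

\begin{proposition}\label{mainterm}
We have $\sum_\bn M(\bn)=q^nQ_{k,l}(n;h)+O(C^nq^{n-n/(2k)})$.
\end{proposition}

\begin{proof}
As $\gamma$ varies, $\gamma h$ is equidistributed over the classes modulo $a$ whose greatest common divisor with $a$ is $(a,h)$. Comparing Euler factors gives, for $|v|<1$,
\[
\sum_{\substack{f\text{ monic}\\(f,a)=(a,h)}}d_l(f)\Big(\frac vq\Big)^{\deg(f)}=\frac1{(1-v)^l}\prod_{P\mid a}\ \int_{\min\{v_P(\xi),v_P(a)\}=v_P((a,h))}Y_P(\xi;v)\,d\xi.
\]
Since $Y_P$ is invariant under units, each class contributes equally to these integrals. Hence
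\[
\overline U(a)=q^n[v^n]\ \frac1{(1-v)^l}\prod_P\ \int_{v_P(\xi)\geqs v_P(a)}Y_P(\xi+h;v)\,d\xi,
\]
where the factors with $P\nmid a$ are equal to $1$.

Multiply the last product by $\prod_{i<k}u_i^{\deg(a_i)}$, for small $u_i$, and sum over all monic $a_1,\dots,a_{k-1}$. The result is
\[
\prod_P\int_{\mathcal O_P}Y_P(\xi+h;v)\sum_{j_1+\dots+j_{k-1}\leqs v_P(\xi)}\ \prod_{i<k}u_i^{j_i\deg(P)}\,d\xi=\frac{A(u_1,\dots,u_{k-1},1;v)}{\prod_{i<k}(1-u_i)},
\]
because $\prod_P(1-u^{\deg(P)}/|P|)=1-u$. Thus
\[
M(\bn)=q^n[u_1^{n_1}\cdots u_{k-1}^{n_{k-1}}v^n]\ \frac{A(u_1,\dots,u_{k-1},1;v)}{(1-v)^l\prod_{i<k}(1-u_i)}.
\]

Let $u_1,\dots,u_{k-1},v$ have modulus $1/2$. Moving the contour to $|u_k|=q^{1/2}$ and using Lemma~\ref{euler}, we get
\[
[u_k^{n_k}]\frac{A(\bu;v)}{1-u_k}=A(u_1,\dots,u_{k-1},1;v)+O(C^nq^{-n_k/2}).
\]
Extracting the other coefficients on circles of radius $1/2$ costs a factor $O(4^n)$. Therefore
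\[
M(\bn)=q^n[u_1^{n_1}\cdots u_k^{n_k}v^n]\ \frac{A(\bu;v)}{(1-v)^l\prod_{i\leqs k}(1-u_i)}+O(C^nq^{n-n/(2k)}).
\]
The first term is symmetric in $\bn$, and its sum over $\bn$ is
\[
q^n[u^nv^n]\ \frac{A(u,\dots,u;v)}{(1-u)^k(1-v)^l}.
\]
Move the $u$-contour to $|u|=q^{1/2}$, keeping $|v|=1/2$. In the residue at $u=1$, move the $v$-contour to $|v|=q^{1/2}$. The double residue is \eqref{defQ}, and by Lemma~\ref{euler} the two remaining integrals are $O(C^nq^{-n/2})$.
\end{proof}

\section{Bounding the error terms}

We start with $E_1$. By Lemma~\ref{betti} and the trace formula, $S_K(\lambda)$ is a sum of at most $C^n$ alternating traces of Frobenius. Each is taken on a direct summand, of total dimension at most $C^n$, of the cohomology in Proposition~\ref{vanish}, with $K$ in place of $H$. The eigenvalues in degree $i$ have modulus at most $q^{i/2}$ by \cite[Th\'eor\`eme 3.3.1]{weil2}. Hence
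\[
|S_K(\lambda)|\leqs C^nq^{(K+\delta)/2}\ll C^n\min\{|h|^{1/2}q^{\vartheta K},\,q^{\vartheta_rK}\},\qquad\vartheta_r=\max\Big\{\vartheta,1-\frac1{2r}\Big\}.
\]
Both $\vartheta$ and $\vartheta_r$ are less than $1$, so with either bound the sum in \eqref{E1} is a convergent geometric series. We conclude that
\begin{equation}\label{E1bound}
E_1\ll C^n\min\{|h|^{1/2}|I|^\vartheta,\,|I|^{\vartheta_r}\}.
\end{equation}

For $E_2(\bn)$ we use the following estimate. For squarefree $a$ coprime to $h$, a stronger one is proved in \cite{sawinprog}.

\begin{proposition}\label{prog}
If $a$ is monic of degree $n-N$, with $N\geqs0$, then
\[
U(a,h)-\overline U(a)\ll C^n|a/\rad(a)|^{1/2}q^{\vartheta N}.
\]
\end{proposition}

\begin{proof}
Since $d_l\leqs l^n$ on $\cM_n$, we may assume that $N\geqs2$. Take $c=h$ in \S\ref{subsec:prog}. For $\gamma\in G(\mathbb F_{q^\nu})$, let $U_\nu(\gamma)$ be the sum $U(a,\gamma h)$ formed over $\mathbb F_{q^\nu}$. Over every such field, $d_l$ is the trace function of the same sum of direct summands of $\cK$. So the trace formula, Lemma~\ref{betti}, Proposition~\ref{lisse} and Deligne's bound give
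\begin{equation}\label{Unu}
|U_\nu(\gamma)-\tau_\nu(\gamma)|\leqs C^nq^{\nu w/2}.
\end{equation}
Here $\tau_\nu$ is the contribution of the degrees $i>w$. It is the difference of the trace functions of two mixed lisse sheaves on $G$, each of rank at most $C^n$.

Put $b=(a,h)$ and $a_0=a/b$. Then $U_\nu(\gamma)$ is the sum of $d_l(bf)$ over monic $f$ of degree $n-\deg(b)$ in the reduced class $\gamma h/b$ modulo $a_0$. For a character $\chi$ modulo $a_0$ over $\mathbb F_{q^\nu}$, the series $\sum_fd_l(bf)\chi(f)u^{\deg(f)}$ is the $l$-th power of the $L$-function of $\chi$, multiplied by a polynomial whose coefficients are bounded in terms of $n$ and $l$. If $\chi$ is nonprincipal, Weil's Riemann hypothesis shows that its coefficient of $u^{n-\deg(b)}$ is $O_{n,l}(q^{\nu(n-\deg(b))/2})$. By orthogonality of characters, the variance of $U_\nu$ is
\[
O_{n,l}\big(q^{\nu(n-\deg(b)-\deg(a_0))}\big)=O_{n,l}(q^{\nu N}).
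\]

Together with \eqref{Unu}, this shows that the mean square of $\tau_\nu(\gamma)-\tau_\nu(\gamma')$ on $G\times G$ is $O_{n,l}(q^{\nu w})$. Lemma~\ref{meansq} now gives $|\tau_1(\gamma)-\tau_1(\gamma')|\leqs4C^nq^{w/2}$. So $U_1(1)-U_1(\gamma)\ll C^nq^{w/2}$ for every $\gamma$, and we average over $\gamma$.
\end{proof}

If $b^2$ is the largest monic square dividing $a$, then $|a/\rad(a)|^{1/2}\leqs|b|$. Therefore
\[
\sum_{a\in\cM_e}|a/\rad(a)|^{1/2}\leqs\sum_{\substack{b\text{ monic}\\ \deg(b)\leqs e/2}}\frac{q^e}{|b|}\leqs(e+1)q^e.
\]
Each $a$ occurs at most $k^n$ times in \eqref{E2}. Proposition~\ref{prog} with $N=n_k\geqs n/k$ thus gives
\begin{equation}\label{E2bound}
\sum_\bn|E_2(\bn)|\ll C^nq^{n-(1-\vartheta)n/k}.
\end{equation}

\section{Proof of the main theorems}

Theorem~\ref{equi} is the combination of \eqref{E1} and \eqref{E1bound}.

Since $1-\vartheta<1/2$, Proposition~\ref{mainterm} and \eqref{E2bound} give
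\[
\frac1{q^n}\sum_{f\in\cM_n}d_k(f)d_l(f+h)=Q_{k,l}(n;h)+O\big(C^nq^{-(1-\vartheta)n/k}\big).
\]
Insert this in Theorem~\ref{equi} with $r=2$ and $(c_1,c_2)=(0,1)$. As $\max\{\vartheta,3/4\}\leqs5/6$, we obtain Theorem~\ref{main}.

In Corollary~\ref{sqrt}, the condition $|I|\leqs q^{n/k}$ gives $|I|q^{-(1-\vartheta)n/k}\leqs|I|^\vartheta$. If $p\geqs\max\{2/\epsilon,C^{2/\epsilon^2}\}$, then $\vartheta\leqs1/2+\epsilon/2$ and $C^n\leqs q^{\epsilon^2n/2}\leqs|I|^{\epsilon/2}$. The corollary follows.

For Theorem~\ref{twist}, split $\cM_n$ into $q^L$ intervals of size $q^{n-L}$ and apply Theorem~\ref{equi} to each. The character $\chi$ is constant on each interval and these constants sum to zero, so the main terms cancel. The errors total $O(C^n|h|^{1/2}q^{L+\vartheta(n-L)})$, as required.

Lastly, Corollary~\ref{primes} follows from Theorem~\ref{equi} and \eqref{gwx}, since $|I|q^{-n/24}\leqs|I|^{1/2}$ when $|I|\leqs q^{n/12}$.

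\end{document}
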